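\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\fM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Non-linear horocycles and gaps between squares and cubes]{Non-linear horocycles in $\SL(2,\R)\ltimes\R^3$\\ and gaps between squares and cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

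\begin{abstract}
We prove an asymptotic formula for the number of solutions of $0<|x^3-y^2|\le K$ with $X<x\le 2X$, valid for $X^{33/34+\eps}\le K\le X/2$. This amounts to counting the points of $n^{3/2}\bmod 1$ in intervals shorter than the square root barrier permits. It lowers the bound $X^{1/2+\eps}$ of Elkies for the number of near misses in Hall's problem to $X^{8/17+\eps}$. We deduce that Hall's conjecture implies that almost all Mordell curves have no integral point and that almost all cubic fields are not monogenic.
\end{abstract}

\maketitle

\section{Introduction}

The theorems of Ratner \cite{Ratner} turn a number of questions about the fine distribution of sequences modulo $1$ into questions about long unipotent orbits. Thus Elkies and McMullen \cite{EM} derived the gap distribution of $\sqrt n\bmod 1$ from the equidistribution of a non-linear lift of a closed horocycle to $\SL(2,\R)\ltimes\R^2$. Following Str\"ombergsson \cite{Str}, Browning and Vinogradov \cite{BV} made this effective. The same mechanism is present, one dimension higher, in earlier work of Elkies \cite{Elkies} on the sequence $n^{3/2}$. There it bears on a classical question: how close can a square be to a cube? Our aim is to obtain quantitative results in this second setting.

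Hall's conjecture \cite{Hall}, in the form that follows from the $abc$ conjecture, asserts that
\begin{equation}\label{eq:hall}
|x^3-y^2|\gg_\eps x^{1/2-\eps}
\end{equation}
for all $x,y\in\N$ with $x^3\ne y^2$. It rests on the expectation that
\[
N(X,K)=\#\{(x,y)\in\N^2\colon X<x\le 2X,\ 0<|x^3-y^2|\le K\}
\]
is close to the corresponding area, which is about $(2-\sqrt2)KX^{-1/2}$.

The value $K=X$ is a natural barrier. It corresponds to $\|x^{3/2}\|\ll X^{-1/2}$, and even square root cancellation in every Weyl sum $\sum_x e(hx^{3/2})$ would leave an error as large as the main term. Elkies \cite{Elkies} reached this barrier by lattice reduction, proving that $N(X,K)\ll X^{1/2+\eps}$ for $K\ll X$. As far as we know, this bound has not been improved for any $K\ge X^{1/2}$, and no asymptotic formula has been available for $K\le X$.

At the barrier one family of solutions has to be set aside. Let $\zeta$ be the nearest integer to $\sqrt x$ and write $x=\zeta^2+h$. We call $(x,y)$ \emph{trivial} if $2y=3x\zeta-\zeta^3$, in which case
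\begin{equation}\label{eq:trivial}
y=\zeta^3+\tfrac32\zeta h,\qquad x^3-y^2=h^2\left(\tfrac34\zeta^2+h\right).
\end{equation}
The trivial pairs with $h=0$ are the solutions of $x^3=y^2$. Our main result shows that the remaining pairs are distributed according to area, both at the barrier and a fixed power beyond it.

\begin{theorem}\label{th:main}
Let $\eps>0$. There exists $\kappa>0$ such that for every $\Phi\in C_c^\infty((0,\infty)\times\R)$ and $X^{33/34+\eps}\le K\le X$ we have
\[
\sum_{\substack{(x,y)\in\N^2\\ \text{non-trivial}}}\Phi\left(\frac xX,\frac{x^3-y^2}{K}\right)
=\frac{K}{2\sqrt X}\iint\Phi(r,s)\,\frac{dr\,ds}{r^{3/2}}+O_{\Phi,\eps}\left(KX^{-1/2-\kappa}\right).
\]
In particular $N(X,K)\sim(2-\sqrt2)KX^{-1/2}$ as $X\to\infty$, uniformly for $X^{33/34+\eps}\le K\le X/2$.
\end{theorem}

The method also applies to intervals centred anywhere on the circle, with a slightly weaker exponent. Put
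\[
M(N;t,\delta)=\#\{N<n\le 2N\colon n^{3/2}\in[t,t+\delta]\bmod 1\}.
\]

\begin{theorem}\label{th:second}
Let $\eps>0$. As $N\to\infty$ we have $M(N;t,\delta)\ge(1-o(1))\delta N$, uniformly for $t\in\R$ and $N^{-27/52+\eps}\le\delta\le N^{-1/2}$. If moreover $|t-r/s|\ge N^{-1/2+\eps}$ for all rationals $r/s$ with $1\le s\le N^{1/16}$, then $M(N;t,\delta)\sim\delta N$.
\end{theorem}

Hence the largest gap among the first $N$ points of $n^{3/2}\bmod 1$ is $O(N^{-27/52+\eps})$. For $\sqrt n\bmod 1$ the largest gap has exact order $N^{-1/2}$.

\medskip

Theorem \ref{th:main} has consequences for integral points on the Mordell curves $y^2=x^3+k$.

\begin{cor}\label{cor:mordell}
For $K,X\ge1$, the number of $(x,y)\in\Z^2$ with $x\le X$ and $0<|x^3-y^2|\le K$ is
\[
O_\eps\left((KX)^\eps\,(K^{5/6}+X^{8/17})\right).
\]
\end{cor}

Hall's conjecture confines all solutions to $x\ll K^{2+\eps}$. In that range the bound of Elkies gives $K^{1+\eps}$, which just fails to say anything about a typical $k$. Any improvement of the exponent $\frac12$ changes this.

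\begin{cor}\label{cor:hall}
Assume \eqref{eq:hall}. Then each of the following is $O_\eps(K^{16/17+\eps})$:
\begin{enumerate}
\item the total number of integral points on the curves $y^2=x^3+k$ with $0<|k|\le K$;
\item the number of elliptic curves over $\Q$ with minimal discriminant in $[-K,K]$;
\item the number of monogenic cubic fields with discriminant in $[-K,K]$.
\end{enumerate}
\end{cor}

Since there are $\asymp K$ cubic fields of discriminant in $[-K,K]$ by \cite{DH}, the monogenic ones have density zero under \eqref{eq:hall}. Unconditionally, a positive proportion are known not to be monogenic; see \cite{ABS}. The order of magnitude predicted for (2) is $K^{5/6}$, by Brumer and McGuinness \cite{BM}. For the density zero statements it would be enough to have $|x^3-y^2|\gg x^{\theta}$ for a single $\theta>\frac8{17}$.

We stress that Corollary \ref{cor:hall} is conditional, and that we make no progress on \eqref{eq:hall} itself. Nor do we reach the scale $1/N$ of the gap distribution of $n^{3/2}\bmod1$. There is no reason to think that our exponents are optimal.

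\medskip

Let us describe the proof. Put $Z=\sqrt X$. As in \cite{Elkies}, we expand $x^{3/2}$ about a nearby square. The problem becomes one of counting the polynomials $g$, in a coset $\cG$ of the lattice of integral quadratic polynomials, which have nearly a double root $\beta\in[0,1)$. As $\beta$ varies, the affine lattices
\[
\left\{\left(Zg(\beta),\,g'(\beta),\,g''(\beta)/2Z\right)\colon g\in\cG\right\}
\]
trace out a lift of a closed horocycle of length $Z$ to a quotient of $\SL(2,\R)\ltimes\R^3$. The lift is non-linear because the elements of $\cG$ are cubic. We must average over it a function that is unbounded and whose target shrinks polynomially.

We cut the horocycle into Farey arcs. On each arc the count is the value of essentially one fixed function on the fibre $\R^3/\Z^3$, at a point depending on the arc. We control only one coordinate of this point, namely $p^3/q\bmod 1$ on the arc at $p/q$. This is enough, because the Fourier coefficients of the function lie near a cone, so that the decoupling theorem of Bourgain and Demeter \cite{BD} bounds its sixth moment.

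Several of these ideas have precedents. The use of the curvature of the cone to exploit one-dimensional non-concentration comes from the theory of restricted projections \cite{KOV,GGM}, which also underlies the effective Ratner theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. The division into a mean value estimate and a spacing problem recalls the Bombieri--Iwaniec method \cite{BI}, in the form given to it by Bourgain \cite{Bourgain}. Major arcs are excised as in the work of Radziwi\l\l\ and Technau \cite{RT} on $\sqrt n\bmod1$. For rational points near a plane curve, Smith \cite{Smith} has recently obtained lower bounds beyond the analogous barrier, using \cite{LMWY}. Hall's problem concerns integral points and is not covered by that work.

\medskip

The paper is organised as follows. In Section \ref{sec:lattices} we pass to cubic polynomials and state the main estimate, Proposition \ref{prop:minor}. Section \ref{sec:major} treats the major arcs. Section \ref{sec:moment} contains the sixth moment bound, which is used in Section \ref{sec:minor} to prove Proposition \ref{prop:minor}. Theorems \ref{th:main} and \ref{th:second} are deduced in Section \ref{sec:theorems}, and the corollaries in Section \ref{sec:corollaries}.

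\begin{notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The parameter $Z$ is always sufficiently large. Implied constants may depend on the small exponents $\eps,\eta,\kappa$ and on the weight functions, but never on $Z$, $\lambda$ or $t$.
\end{notation}

\section{Affine lattices of cubic polynomials}\label{sec:lattices}

Let $\cP$ be the space of real polynomials of degree at most $2$, with Lebesgue measure on the coefficients. Let $\cP_\Z$ be the lattice of those with integer coefficients. For $t\in\R$ and $P_0\in\cP_\Z$ put
\[
\phi(u)=\tfrac16\left(u^3+P_0(u)+2t\right),\qquad \cG=\phi+\cP_\Z.
\]
If $g\in\cG$ has two distinct real critical points, then it can be written uniquely as
\begin{equation}\label{eq:coords}
g(u)=\tfrac16(u-\beta)^3+z(u-\beta)^2+c,\qquad z>0.
\end{equation}
We regard $z,\beta,c$ as functions of $g$. Elements of $\cG$ not of this form are ignored.

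\begin{lemma}\label{lem:bijection}
Fix $t\in\R$. For $(x,y)\in\N\times\Z$ let $\zeta=\lfloor\sqrt x\rfloor$ and
\[
g(u)=\tfrac16\left((\zeta+u)^3-3x(\zeta+u)+2y+2t\right).
\]
This defines a bijection from $\N\times\Z$ onto the set of $g$ with $\beta\in[0,1)$ in a disjoint union of $12$ of the cosets $\cG$. Moreover
\[
z=\tfrac12\sqrt x,\qquad\beta=\sqrt x-\zeta,\qquad c=\tfrac13\left(y+t-x^{3/2}\right).
\]
\end{lemma}

\begin{proof}
The formulae for $z,\beta,c$ follow from the identity $w^3-3s^2w+2s^3=(w-s)^3+3s(w-s)^2$ with $w=\zeta+u$ and $s=\sqrt x$. Next, $6g=u^3+a_2u^2+a_1u+a_0+2t$ with
\[
a_2=3\zeta,\qquad a_1=3(\zeta^2-x),\qquad a_0=\zeta^3-3x\zeta+2y.
\]
As $(\zeta,x,y)$ runs over $\Z^3$ we obtain exactly the triples with $3\mid a_1$, $3\mid a_2$ and $a_0\equiv a_1a_2\bmod 2$. These form $12$ classes modulo $6$. Finally, if such a $g$ has $\beta\in[0,1)$, then $(\zeta+\beta)^2=x$ and $\zeta+\beta=2z>0$. Hence $x\ge1$ and $\zeta=\lfloor\sqrt x\rfloor$.
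\end{proof}

Fix $C\ge1$ and let $Z^{-1}\le\lambda\le1$. We say that $g\in\cG$ is \emph{admissible} if
\[
\beta\in[0,1),\qquad C^{-1}Z\le z\le CZ,\qquad |c|\le C\lambda/Z.
\]
Let $F$ be a smooth function supported in $[C^{-1},C]\times[-C,C]$, and write $F(g)=F(z/Z,Zc/\lambda)$. Given $1\le B\le Z^{1/4}$, we define the \emph{major arcs} $\fM$ to be the set of $\beta$ for which there are coprime $p,q$ with
\begin{equation}\label{eq:major}
1\le q\le (Z/B)^{1/2},\qquad |q\beta-p|\le\left(\lambda/ZB\right)^{1/2}.
\end{equation}

\begin{prop}\label{prop:minor}
Let $0<\eta<\frac1{26}$, or let $0<\eta<\frac1{17}$ and $t=0$. Let $\kappa>0$ be sufficiently small in terms of $\eta$, put $B=Z^\kappa$, and suppose that $Z^{-\eta}\le\lambda\le1$. Then there is a function $\omega\colon\cG\to[0,1]$, vanishing unless $Z^{-1/2}<\beta<1-Z^{-1/2}$, such that
\begin{equation}\label{eq:minor}
\sum_{g\in\cG}\omega(g)F(g)=2\lambda Z\iint aF(a,b)\,da\,db+O\left(\lambda ZB^{-1/2}\right).
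\end{equation}
Moreover, there are only $O(\lambda Z/B)$ admissible $g$ with $\omega(g)<1$ and $\beta\notin\fM$.
\end{prop}

We close this section with a lattice point estimate that will be used three times. For $Y,A\ge1$, call $\theta\in\R$ \emph{$(Y,A)$-minor} if
\[
\max\left\{n^2/Y,\ Y(n\theta-m)^2\right\}\ge 1/A\quad\text{for all non-zero $(m,n)\in\Z^2$.}
\]

\begin{lemma}\label{lem:lattice}
Let $\theta$ be $(Y,A)$-minor and let $r>0$. Then
\[
\#\left\{R\in\cP_\Z\colon \max\{Y|R(\theta)|,\ |R'(\theta)|,\ |R''|/2Y\}\le r\right\}\ll 1+Ar+Ar^2+r^3.
\]
\end{lemma}

\begin{proof}
The vectors $(y_0,y_1,y_2)=(YR(\theta),R'(\theta),R''/2Y)$ form a lattice of covolume $1$. Let $\lambda_1\le\lambda_2\le\lambda_3$ be its successive minima for the maximum norm. The discriminant of $R$ is the integer $y_1^2-4y_0y_2$, so it vanishes if the vector has norm at most $\frac15$. A non-zero $R$ of discriminant zero is an integer multiple of some $(nu-m)^2$, and therefore has norm at least $1/A$. Hence $\lambda_1\gg1/A$.

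Two independent vectors of norm at most $\frac1{10}$ would span a plane on which the discriminant vanishes, which is impossible. Hence $\lambda_2\gg1$. The number of lattice points of norm at most $r$ is $\ll\prod_i(1+r/\lambda_i)$, and $\lambda_1\lambda_2\lambda_3\asymp1$. The lemma follows.
\end{proof}

\section{Major arcs}\label{sec:major}

Here we only need an upper bound. The argument is a refinement of the one in \cite{Elkies}. For $1\le q\le(Z/B)^{1/2}$, let $N_q$ be the number of admissible $g$ for which \eqref{eq:major} holds with some $p$ coprime to $q$. Note that
\begin{equation}\label{eq:cubes}
6q^2\phi(p/q)\equiv p^3/q+2tq^2\bmod 1,
\end{equation}
and put $d_q=\min_{(p,q)=1}\|p^3/q+2tq^2\|$.

\begin{lemma}\label{lem:major}
We have $N_q\ll Z^\eps\left(\lambda(Z/B)^{1/2}+n_q\right)$, where
\[
n_q=\min\left\{\frac Z{q^2},\ \frac{\lambda}{d_q}+\frac{\lambda Z^{1/2}}{qd_q^{1/2}}\right\}.
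\]
\end{lemma}

\begin{proof}
Fix $p$, which necessarily lies in $[0,q]$. To each $g$ we attach
\[
w=q^2g(p/q),\qquad v=g'(p/q),\qquad z_1=\tfrac12g''(p/q).
\]
We have $w\in q^2\phi(p/q)+\Z$. An element of $\cP_\Z$ vanishing at $p/q$ is divisible by $qu-p$ in $\Z[u]$. Therefore $v$ lies in a fixed coset of $\Z$ once $w$ is given, and $z_1$ lies in a fixed coset of $q^2\Z$ once $w$ and $v$ are given.

Put $\Delta=p/q-\beta$, so that $|\Delta|^3\le\lambda/Z$. By \eqref{eq:coords},
\[
w/q^2=c+z\Delta^2+\tfrac16\Delta^3,\qquad v=2z\Delta+\tfrac12\Delta^2,\qquad z_1=z+\tfrac12\Delta.
\]
It follows from \eqref{eq:major} that
\[
w\ll\lambda/B,\qquad z_1\asymp Z,\qquad \frac{w}{q^2}-\frac{v^2}{4z_1}\ll\frac\lambda Z.
\]

Let $\mu=\lambda q^2/Z$ and fix $w$. If $w\ll\mu$, then $v\ll1$, and there are $O(Z/q^2)=O(\lambda/\mu)$ choices for $(v,z_1)$. If $|w|$ exceeds a large multiple of $\mu$, then $v\ll(Z|w|)^{1/2}/q$. Each such $v$ confines $z_1$ to an interval of length $O(Z\mu/|w|)$, which leaves $O(1+\lambda/|w|)=O(\lambda/|w|)$ choices. In both cases the number of $g$ with a given $w$ is $O(n(|w|))$, where
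\[
n(x)=\frac{\lambda}{x+\mu}+\frac{\lambda Z^{1/2}}{q(x+\mu)^{1/2}}.
\]

Now let $p$ vary. By \eqref{eq:cubes} the possible values of $w$ are spaced at least $1/6q$ apart, and they satisfy $|w|\ge d_q/6$. Each arises from $O(q^\eps)$ values of $p$, since a unit modulo $q$ has at most this many cube roots. As $n$ is decreasing,
\[
N_q\ll q^\eps\left(n(d_q/6)+q\int_0^{O(\lambda/B)}n(x)\,dx\right)
\ll q^\eps\left(n_q+\lambda q\log Z+\lambda^{3/2}(Z/B)^{1/2}\right).
\]
This suffices, since $q\le(Z/B)^{1/2}$.
\end{proof}

Summed over $q$, the first term in Lemma \ref{lem:major} contributes $O(\lambda Z^{1+\eps}/B)$. If $\lambda=B=1$, then every $\beta$ lies in $\fM$ by Dirichlet's theorem. Using $n_q\le Z/q^2$, we recover the bound of Elkies:
\begin{equation}\label{eq:elkies}
\#\{g\in\cG\colon \beta\in[0,1),\ z\asymp Z,\ c\ll1/Z\}\ll Z^{1+\eps},
\end{equation}
uniformly in $t$.

\section{A sixth moment estimate}\label{sec:moment}

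In this section $B=Z^\kappa$, and $V$ is a parameter with $B^4\lambda^{-2}\le V\le Z$. Put $\sigma=\sqrt\lambda/V$ and $\theta_j=j\sigma$ for $j\in\Z$. Let $J$ be the set of $j$ such that $\theta_j\in(0,1)$ and $\theta_j$ is $(1/\sigma,B^2/\sqrt\lambda)$-minor. Fix a smooth $\psi\ge0$, supported in $[-1,1]$, with $\sum_j\psi(r-j)=1$, and define
\[
\chi_V(\theta)=\sum_{j\in J}\psi(\theta/\sigma-j).
\]
Taking $n=1$ in the definition of a minor point shows that $\chi_V$ is supported in $[2\sigma,1-2\sigma]$. If $\theta\in[0,1]$ and $\chi_V(\theta)<1$, then $\theta$ is within $\sigma$ of some $\theta_j$ with $j\notin J$. There are then integers $0\le m\le n$ with
\begin{equation}\label{eq:localmajor}
1\le n\le V^{1/2}/B,\qquad |n\theta-m|\le 2\lambda^{1/2}V^{-1/2}/B.
\end{equation}
In particular $\int_0^1(1-\chi_V)\ll B^{-2}$.

We write a polynomial $R\in\cP$ with positive leading coefficient as
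\begin{equation}\label{eq:R}
R(\theta)=Va\,(\theta-\theta_*)^2+\lambda b/V.
\end{equation}
In these coordinates $dR=2\lambda V a\,da\,d\theta_*\,db$. Let $\Omega(a,\theta,b)$ be a smooth function supported in a fixed compact subset of $\{a>0\}$. Put $W(R)=\chi_V(\theta_*)\Omega(a,\theta_*,b)$, and $W(R)=0$ for all other $R$.

\begin{prop}\label{prop:moment}
For all $\Psi\in\cP$ we have
\[
\sum_{R\in\Psi+\cP_\Z}W(R)=\int_\cP W+\sum_Lf_L(\Psi)+O\left(\lambda VB^{-1/2}\right).
\]
Here $L$ runs over $O(\log Z)$ values, independent of $\Omega$, with $1\le L\ll BV/\lambda$. Each $f_L$ is a trigonometric polynomial on $\cP/\cP_\Z$ with frequencies of size $O(L)$, and
\[
\|f_L\|_6\ll B^2V^{1/2}.
\]
The constants in the two estimates are $O(\|\Omega\|_{C^k})$ for some $k$ depending only on $\kappa$.
\end{prop}

We use $\ell^2$ decoupling for the cone \cite[Thm.~1.2]{BD} in the following periodic form. It follows from the form on $\R^3$ by a linear change of variables, after multiplying by a Schwartz function with very small Fourier support.

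\begin{lemma}[Bourgain--Demeter]\label{lem:BD}
Let $0<s\le1$ and $L\ge1$. Let $f$ be a trigonometric polynomial on $\R^3/\Z^3$ whose frequencies $(\xi_0,\xi_1,\xi_2)$ satisfy
\[
L/2<|\xi_0|\le L,\qquad \xi_1\ll L,\qquad \xi_1^2-\xi_0\xi_2\ll s^2L^2.
\]
Partition $\R$ into intervals $\tau$ of length $s$, and let $f_\tau$ be the part of $f$ with $\xi_1/\xi_0\in\tau$. Then
$\|f\|_6\ll_\eps s^{-\eps}\left(\sum_\tau\|f_\tau\|_6^2\right)^{1/2}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Let $\xi\in\Z^3$ act on $\cP$ by $\xi\cdot(a_0+a_1\theta+a_2\theta^2)=\xi_0a_0+\xi_1a_1+\xi_2a_2$. We associate to $\xi$ the polynomial and the integer
\[
\xi(\theta)=\xi_0\theta^2-2\xi_1\theta+\xi_2,\qquad D=\xi_1^2-\xi_0\xi_2=\tfrac14\xi'(\theta)^2-\xi_0\xi(\theta).
\]
Write $W=\sum_{j\in J}W_j$ according to the definition of $\chi_V$. By Poisson summation,
\[
\sum_{R\in\Psi+\cP_\Z}W(R)=\int_\cP W+\sum_{j\in J}\sum_{\xi\ne0}\widehat W_j(\xi)\,e(\xi\cdot\Psi).
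\]

On the support of $W_j$ we put $\theta_*=\theta_j+\sigma r$. Since $\lambda/V=V\sigma^2$, we find that
\[
R(\theta)=V\sigma^2(b+ar^2)-2V\sigma ar\,(\theta-\theta_j)+Va\,(\theta-\theta_j)^2.
\]
The map $(a,r,b)\mapsto(b+ar^2,-2ar,a)$ is a fixed diffeomorphism on $\{a>0\}$. Thus $W_j$ is a smooth bump function adapted to a box of volume $V^3\sigma^3=\lambda^{3/2}$, and for every $k$ we have
\[
\widehat W_j(\xi)\ll_k\lambda^{3/2}(1+\|\xi\|_j)^{-k},\qquad
\|\xi\|_j=\max\left\{V|\xi(\theta_j)|,\ \sqrt\lambda\,|\xi'(\theta_j)|,\ \lambda|\xi_0|/V\right\}.
\]
Put $E=B^{1/10}$ and $\Xi_j=\{\xi\ne0\colon\|\xi\|_j\le E\}$. On taking $k$ large, the terms with $\xi\notin\Xi_j$ contribute $O(Z^{-1})$ in total. Lemma \ref{lem:lattice} with $Y=1/\sigma$, $A=B^2/\sqrt\lambda$ and $r=E/\sqrt\lambda$ gives
\begin{equation}\label{eq:Xi}
\#\Xi_j\ll E^3B^2\lambda^{-3/2}\qquad(j\in J).
\end{equation}

Let $L_0=V\sqrt\lambda/B^2$, so that $L_0\ge E/\sqrt\lambda$. For $L_0\le L\le 2EV/\lambda$, let $\mathcal I(L)$ be the number of pairs $(j,\xi)$ with $j\in J$, $\xi\in\Xi_j$ and $|\xi_0|\le L$. We claim that
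\begin{equation}\label{eq:incidence}
\mathcal I(L)\ll E^3BL/\lambda.
\end{equation}
For such pairs $|\xi|\ll L$ and $D\ll E^2/\lambda$. By the divisor bound, each value of $D$ arises from $O(EL)$ vectors $\xi$.

Suppose first that $D\neq0$. The set where $|\xi(\theta)|\le E/V$ consists of at most two intervals, of total length $O(E/(V\sqrt{|D|}))$. Hence $\xi$ lies in $\Xi_j$ for $O(E/\sqrt{\lambda|D|})$ values of $j$. Summing over $\xi$ and $D$, we obtain $O(E^3L/\lambda)$ pairs.

Suppose next that $D=0$. Then $\xi_0\ne0$, since a non-zero constant polynomial has $\|\xi\|_j\ge V>E$. Now $\theta_j$ lies within $(E/V|\xi_0|)^{1/2}$ of the double root of $\xi(\theta)$. This shows that $|\xi|\ll|\xi_0|$, and that there are $O(E(V/\lambda|\xi_0|)^{1/2})$ values of $j$. There are $O(EL')$ such $\xi$ with $|\xi_0|\asymp L'$, so we obtain $O(E^2(VL/\lambda)^{1/2})$ pairs. This is $O(E^2BL/\lambda)$ because $L\ge L_0$, and \eqref{eq:incidence} follows.

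The terms with $|\xi_0|\le L_0$ therefore contribute
\[
\ll\lambda^{3/2}\mathcal I(L_0)\ll E^3\lambda V/B\le\lambda VB^{-1/2}.
\]
For $L=2L_0,4L_0,\dots$ with $L\le2EV/\lambda$, put
\[
f_L(\Psi)=\sum_{j\in J}\ \sum_{\xi\in\Xi_j,\ L/2<|\xi_0|\le L}\widehat W_j(\xi)\,e(\xi\cdot\Psi).
\]
These account for all the remaining terms. We apply Lemma \ref{lem:BD} with $s=E/(\sqrt\lambda L)$, noting that $\sigma/2\le s\le1$. The frequencies that come from $j$ have $\xi_1/\xi_0=\theta_j+O(s)$. Hence only $O(s/\sigma)$ values of $j$ contribute to each $f_\tau$.

Let $n_{\tau,j}$ be the number of terms that $j$ contributes to $f_\tau$. By the Hausdorff--Young inequality, their sum has $L^6$ norm $O(\lambda^{3/2}n_{\tau,j}^{5/6})$. Cauchy's inequality, \eqref{eq:Xi} and \eqref{eq:incidence} now give
\[
\sum_\tau\|f_\tau\|_6^2\ll\frac s\sigma\,\lambda^3\sum_{\tau,j}n_{\tau,j}^{5/3}
\ll\frac{EV}{\lambda L}\cdot\lambda^3\cdot\left(E^3B^2\lambda^{-3/2}\right)^{2/3}\cdot\frac{E^3BL}{\lambda}=E^6B^{7/3}V.
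\]
Thus $\|f_L\|_6\ll E^4B^{7/6}V^{1/2}\ll B^2V^{1/2}$, as required.
\end{proof}

\section{Minor arcs}\label{sec:minor}

We now prove Proposition \ref{prop:minor}. Let $\nu=2$ if $t=0$, and $\nu=1$ otherwise. Put
\[
Q=(Z/\lambda)^{1/(\nu+2)},\qquad V_0=Z/Q^2=\lambda Q^\nu,\qquad T=B^2\lambda^{-3/2}.
\]
We have $V_0=(\lambda Z)^{1/2}$ if $\nu=2$ and $V_0=(\lambda^2Z)^{1/3}$ if $\nu=1$. Our hypotheses on $\eta$ are exactly what is needed to ensure, for small $\kappa$, that
\begin{equation}\label{eq:V0}
V_0\ge\lambda^{-8}B^{24}.
\end{equation}

\subsection*{The dissection}
Let $p_0/q_0$ and $p_1/q_1$ be neighbouring Farey fractions of order $Q$ in $[0,1]$, labelled so that $q_0\le q_1$. Then $q_1>Q/2$. Mark the points $(p_1+kp_0)/(q_1+kq_0)$ for all $k\ge0$ with $q_1+kq_0\le QT$. We call the intervals between consecutive marked points \emph{arcs}. An interval of length at most $2/(q_0QT)$ is left over next to $p_0/q_0$.

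Let $\mathfrak L$ be the union of the leftover intervals. There are $O(Q^2)$ of them, of total length $O(1/T)$. By \eqref{eq:V0} we have $QT<Z^{1/2}$, so $\mathfrak L$ contains $[0,Z^{-1/2}]$ and $[1-Z^{-1/2},1]$.

Each arc has the form $I=[p/q,p'/q']$ with $p'q-pq'=1$ and $\frac12\le q/q'\le2$. We sort the arcs into classes according to the power of two $H$ with $H/2<q\le H$. Thus $Q/2<H<2QT$. The number of arcs in class $H$ is
\begin{equation}\label{eq:arcs}
\ll\sum_{q_0\le Q}q_0(1+H/q_0)\ll QH.
\end{equation}
For this class we put $V=Z/H^2$. Then $\lambda^{-5}B^{20}\ll V\le4V_0$, so Section \ref{sec:moment} applies. Since $Q^4\ge Z/\lambda$, we also have
\begin{equation}\label{eq:H4}
H^{-4}\ll\lambda/V^2.
\end{equation}

We parametrise $I$ by $\theta\in[0,1]$, setting
\[
\ell(\theta)=q(1-\theta)+q'\theta,\qquad u(\theta)=\frac{p(1-\theta)+p'\theta}{\ell(\theta)}.
\]
Then $\ell\asymp H$ and
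\begin{equation}\label{eq:mobius}
u(\theta)-u(\theta')=\frac{\theta-\theta'}{\ell(\theta)\ell(\theta')}.
\end{equation}
Define $\omega(g)=\chi_V(\theta)$ if $\beta=u(\theta)$ lies in an arc, and $\omega(g)=0$ otherwise.

Let us check the final assertion of the proposition. Suppose that $\beta=u(\theta)$ lies in an arc and $\chi_V(\theta)<1$. Take $m,n$ as in \eqref{eq:localmajor}, and put $p_*=p(n-m)+p'm$ and $q_*=q(n-m)+q'm$. Then
\[
q_*\ll Z^{1/2}/B,\qquad |q_*\beta-p_*|=|n\theta-m|/\ell(\theta)\ll(\lambda/Z)^{1/2}/B.
\]
Hence $\beta\in\fM$. It remains to count the admissible $g$ with $\beta\in\mathfrak L\setminus\fM$.

Cover $\mathfrak L$ by $O(Q^2+Z/(T\sqrt\lambda))$ intervals of length $\sqrt\lambda/Z$. Suppose that one of them contains $\beta_0=\beta(g_0)\notin\fM$ for an admissible $g_0$. Then $\beta_0$ is $(Z/\sqrt\lambda,B/\sqrt\lambda)$-minor. If $g$ is admissible with $\beta$ in the same interval, then $R=g-g_0\in\cP_\Z$ satisfies
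\[
R(\beta_0)\ll\lambda/Z,\qquad R'(\beta_0)\ll\sqrt\lambda,\qquad R''\ll Z.
\]
Lemma \ref{lem:lattice} with $r\ll\sqrt\lambda$ shows that there are $O(B)$ such $g$. The total is $\ll BQ^2+BZ/(T\sqrt\lambda)\ll\lambda Z/B$, as claimed.

\subsection*{Linearisation}
Fix an arc $I$. For $g\in\cG$ put
\[
R_g(\theta)=\ell(\theta)^2\left(g(u(\theta))-\tfrac16\left(u(\theta)-p/q\right)^3\right).
\]
The map $P\mapsto\ell^2\cdot(P\circ u)$ is an automorphism of $\cP_\Z$. Hence $R_g$ runs bijectively over $\Psi_I+\cP_\Z$, where $\Psi_I=R_\phi\in\cP$. The constant coefficient of this polynomial is
\begin{equation}\label{eq:Psi0}
\Psi_I(0)=q^2\phi(p/q).
\end{equation}
Let $\varrho=\ell^2/H^2$. In the coordinates \eqref{eq:R}, define
\[
W_I(R)=\chi_V(\theta_*)\,F\left(\varrho(\theta_*)a,\ b/\varrho(\theta_*)\right).
\]

\begin{lemma}\label{lem:linear}
We have
\[
\sum_{g\in\cG,\ \beta\in I}\omega(g)F(g)=\sum_{R\in\Psi_I+\cP_\Z}W_I(R)+O(\lambda V/B).
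\]
\end{lemma}

\begin{proof}
Suppose that $\beta=u(\theta_g)\in I$, $z\asymp Z$ and $c\ll\lambda/Z$. The quadratic polynomial $(u-\beta)^3-(u-p/q)^3$ is $O(H^{-6})$ on $I$. So \eqref{eq:coords} and \eqref{eq:mobius} give
\[
R_g(\theta)=\frac{z}{\ell(\theta_g)^2}(\theta-\theta_g)^2+c\,\ell(\theta)^2+O(H^{-4}),
\]
where the error is a quadratic polynomial with coefficients of the stated size. The coefficients of $c\ell^2$ are $O(\lambda/V)$. Using \eqref{eq:H4}, we find that the coordinates \eqref{eq:R} of $R_g$ satisfy
\begin{equation}\label{eq:compare}
\theta_*=\theta_g+O(\sigma/V),\qquad \varrho(\theta_*)a=z/Z+O(1/V),\qquad b/\varrho(\theta_*)=Zc/\lambda+O(1/V).
\end{equation}

Conversely, suppose that $W_I(R_g)\ne0$, and put $u_*=u(\theta_*)$. The function $m(u)=(p'-p)-(q'-q)u$ satisfies $m(u(\theta))=1/\ell(\theta)$, so that
\[
g(u)=Va\,\ell(\theta_*)^2(u-u_*)^2+(\lambda b/V)\,m(u)^2+\tfrac16(u-p/q)^3.
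\]
Thus $g(u_*)\ll\lambda/Z$, $g'(u_*)\ll\lambda/V$, and $g''\asymp Z$ on $I$. It follows that $\beta=u_*+O(\lambda/VZ)$, $z\asymp Z$ and $c\ll\lambda/Z$. Since $\theta_*\in[2\sigma,1-2\sigma]$ and $\lambda/VZ\ll|I|\sigma/V$, we have $\beta\in I$. So \eqref{eq:compare} holds in this case too.

As $\chi_V'\ll1/\sigma$, corresponding terms of the two sums differ by $O(1/V)$. Both vanish unless $a\asymp1$, $b\ll1$ and $|\theta_*-\theta_j|\le2\sigma$ for some $j\in J$. In that case
\[
R_g(\theta_j)\ll\lambda/V,\qquad R_g'(\theta_j)\ll\sqrt\lambda,\qquad R_g''\ll V.
\]
Lemma \ref{lem:lattice}, applied to differences, shows that there are $O(B^2)$ such $g$ for each $j$. The total error is $O(B^2/V\sigma)=O(B^2/\sqrt\lambda)$, which is acceptable.
\end{proof}

We have $\sum_IV\ll Z\sum_I|I|\le Z$, so the errors in Lemma \ref{lem:linear} sum to $O(\lambda Z/B)$. Since $du=d\theta/\ell^2$,
\[
\int_\cP W_I=2\lambda V\int_0^1\frac{\chi_V(\theta)}{\varrho(\theta)}\,d\theta\iint aF(a,b)\,da\,db
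=2\lambda Z\,|I|\left(1+O(B^{-2})\right)\iint aF(a,b)\,da\,db.
\]
As $\sum_I|I|=1+O(B^{-2})$, these integrals add up to the main term in \eqref{eq:minor}, with an acceptable error. It remains to show that
\begin{equation}\label{eq:remains}
\sum_I\Bigg|\sum_{R\in\Psi_I+\cP_\Z}W_I(R)-\int_\cP W_I\Bigg|\ll\lambda ZB^{-1/2}.
\end{equation}

\subsection*{The spacing of the points $\Psi_I$}
We first remove the dependence of the weight on $I$. The functions $F(\varrho(\theta)a,b/\varrho(\theta))$ are smooth for $\theta\in[-\frac12,\frac32]$. Their derivatives are bounded, and their supports lie in a compact subset of $\{a>0\}$, uniformly in $I$. Multiply them by a fixed cutoff in $\theta$ equal to $1$ on $[0,1]$, and expand in Fourier series on a fixed box. This writes them as
\[
\sum_{\mathbf k\in\Z^3}\gamma_{\mathbf k}(I)\,\Omega_{\mathbf k}(a,\theta,b),
\]
where $\Omega_{\mathbf k}$ is a fixed bump function times a character. The coefficients $\gamma_{\mathbf k}(I)$ decay faster than any power of $|\mathbf k|$, uniformly in $I$. The constants in Proposition \ref{prop:moment} grow only polynomially in $\mathbf k$. Hence it suffices to prove \eqref{eq:remains} when all arcs of class $H$ carry the same weight $W$, of the type considered in that proposition.

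The error term in Proposition \ref{prop:moment} contributes $O(\lambda ZB^{-1/2})$ to \eqref{eq:remains}. So we must bound $\sum_I|f_L(\Psi_I)|$ over the arcs of class $H$, where
\[
L\ll BV/\lambda\ll BQ^\nu\ll BH^\nu.
\]

Let $\mathcal M$ be the largest number of these arcs for which $\Psi_I$ lies in a single cube of side $1/L$ in $\cP/\cP_\Z$. An arc is determined by its left endpoint. By \eqref{eq:Psi0} and \eqref{eq:cubes}, $\mathcal M$ is at most the largest number of reduced fractions $p/q\in[0,1]$, with $H/2<q\le H$, for which $p^3/q+2tq^2$ lies in a given interval of length $6/L$ modulo $1$.

For each $q$ there are $O(q^\eps(1+q/L))$ such $p$. Thus $\mathcal M\ll H^\eps(H+H^2/L)$ for every $t$. If $t=0$ we can do better. The numbers $p^3/q\bmod1$ are then reduced fractions with denominator $q$. Distinct ones are at least $H^{-2}$ apart, and each occurs $O(H^\eps)$ times. Thus $\mathcal M\ll H^\eps(1+H^2/L)$. In both cases
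\[
\mathcal M\ll B^2H^2/L.
\]

Since $f_L$ has frequencies of size $O(L)$, it equals its convolution with a rapidly decaying kernel of width $1/L$. This gives the standard sampling inequality
\[
\sum_I|f_L(\Psi_I)|^6\ll\mathcal ML^3\|f_L\|_6^6.
\]
By H\"older's inequality, \eqref{eq:arcs} and Proposition \ref{prop:moment},
\begin{align*}
\sum_I|f_L(\Psi_I)|&\ll(QH)^{5/6}\left(B^2H^2L^2\right)^{1/6}B^2V^{1/2}\\
&\ll B^{8/3}(Q/H)^{5/6}ZV^{-1/6}\lambda^{-1/3}\\
&=B^{8/3}(Q/H)^{1/2}ZV_0^{-1/6}\lambda^{-1/3}.
\end{align*}
Summing over $L$ and $H$ gives $O(B^3ZV_0^{-1/6}\lambda^{-1/3})$, which is $O(\lambda Z/B)$ by \eqref{eq:V0}. This proves \eqref{eq:remains}, and with it Proposition \ref{prop:minor}.

\section{Proof of Theorems \ref{th:main} and \ref{th:second}}\label{sec:theorems}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $t=0$, $Z=\sqrt X$ and $\lambda=K/X$, so that $Z^{-1/17+2\eps}\le\lambda\le1$. In the notation of Lemma \ref{lem:bijection} we have $x=4z^2$ and $x^3-y^2=-48cz^3-9c^2$. Put
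\[
F(a,b)=\Phi(4a^2,-48a^3b)\qquad(a>0).
\]
If $C$ is large enough, then
\[
\Phi\left(x/X,(x^3-y^2)/K\right)=F(g)+O(Z^{-4}),
\]
and both weights vanish unless $g$ is admissible. There are trivially $O(X)$ admissible $g$, so we may replace $\Phi$ by $F$. Summing \eqref{eq:minor} over the $12$ cosets gives the main term
\[
24\lambda Z\iint aF(a,b)\,da\,db=\frac{K}{2\sqrt X}\iint\Phi(r,s)\,\frac{dr\,ds}{r^{3/2}}.
\]

If an admissible pair is trivial, then $h\ll1$ by \eqref{eq:trivial}. Hence $\|\sqrt x\|\ll1/Z$ and $\omega(g)=0$. By the last part of Proposition \ref{prop:minor}, it remains to count the admissible non-trivial pairs with $\beta\in\fM$.

Suppose first that $q=1$ in \eqref{eq:major}. Then $6g(p)$ is an integer of size $O(\lambda/B)$, so it vanishes. This says that $w^3-3xw+2y$ vanishes at the nearest integer to $\sqrt x$, so the pair is trivial.

If $q\ge2$, then $d_q\ge1/q$, whence $n_q\ll\lambda q+\lambda(Z/q)^{1/2}$. By Lemma \ref{lem:major} these $q$ contribute
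\[
\ll Z^{\kappa/2}\left(\lambda Z/B+\lambda Z^{3/4}\right)\ll\lambda ZB^{-1/2}.
\]
This proves the first assertion, after renaming $\kappa$.

When $K\le X/2$ and $X$ is large, \eqref{eq:trivial} shows that $N(X,K)$ counts exactly the non-trivial pairs with $X<x\le2X$ and $|x^3-y^2|\le K$. The second assertion follows on approximating the indicator function of $(1,2]\times[-1,1]$ from above and below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second}]
Take $Z=\sqrt N$ and $\lambda=\delta Z$, so that $Z^{-1/26+2\eps}\le\lambda\le1$. By Lemma \ref{lem:bijection}, $M(N;t,\delta)$ is the number of $g$ in the $12$ cosets with $\beta\in[0,1)$ and
\[
(z/Z,\,Zc/\lambda)\in\left(\tfrac12,\tfrac1{\sqrt2}\right]\times\left[-\tfrac13,0\right].
\]
The integral of $24\lambda Za$ over this rectangle is $\lambda Z=\delta N$. The lower bound follows from \eqref{eq:minor} on taking for $F$ a non-negative smooth minorant of the rectangle, since $0\le\omega\le1$.

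For the matching upper bound we take a majorant, and we must show that the major arcs are negligible. We may assume that $B\le Z^{\eps}$ and $2(B/\lambda)^3\le Z^{1/8}$. If $q\le B/\lambda$, then $d_q=2q^2|t-r/2q^3|$ for some integer $r$. The hypothesis on $t$ gives $d_q\ge q^2B^2/Z$, and so $n_q\ll\lambda Z/(q^2B)$. For $q>B/\lambda$ we use $n_q\le Z/q^2$. Hence $\sum_qn_q\ll\lambda Z/B$. Lemma \ref{lem:major} now shows that there are $O(\lambda ZB^{-1/2})$ admissible $g$ with $\beta\in\fM$, which completes the proof.
\end{proof}

\section{Proof of Corollaries \ref{cor:mordell} and \ref{cor:hall}}\label{sec:corollaries}

\begin{proof}[Proof of Corollary \ref{cor:mordell}]
We claim that
\begin{equation}\label{eq:upper}
N(X,K)\ll X^\eps\left(X^{8/17}+KX^{-1/2}\right)
\end{equation}
for all $X,K\ge1$. For $K\le X/2$ this follows from Theorem \ref{th:main}, since $N(X,K)$ increases with $K$. For $K>X/2$, the pairs that we count have $|y-x^{3/2}|\le KX^{-3/2}$. We cover this range by $O(K/X)$ intervals of length $X^{-1/2}$. By Lemma \ref{lem:bijection} and \eqref{eq:elkies}, each interval accounts for $O(X^{1/2+\eps})$ pairs. This proves \eqref{eq:upper}.

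The solutions with $x\le2K^{1/3}$ have $x\ll K^{1/3}$ and $y\ll K^{1/2}$, so there are $O(K^{5/6})$ of them. For the others $y\neq0$, and we may assume that $y>0$. Summing \eqref{eq:upper} over dyadic ranges of $x$ between $2K^{1/3}$ and $X$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hall}]
By \eqref{eq:hall} we may take $X\ll K^{2+\eps}$ in Corollary \ref{cor:mordell}, which gives (1).

An elliptic curve over $\Q$ is determined by the invariants $c_4,c_6$ of a minimal model, and these are integers with $c_4^3-c_6^2=1728\Delta$. So (2) follows from (1).

Finally, suppose that the ring of integers of a cubic field is generated by a root of $w^3+bw^2+cw+d\in\Z[w]$. The discriminant $\Delta$ of the field is then the discriminant of this polynomial. The integers
\[
x=4(b^2-3c),\qquad y=4(2b^3-9bc+27d)
\]
satisfy $x^3-y^2=432\Delta$. They determine the polynomial up to a rational translation of $w$, and hence they determine the field. So (3) also follows from (1).
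\end{proof}

\end{document}
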